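\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
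\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{Arithmeticity and the hyperbolic lattice point problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Phillips and Rudnick observed that the remainder in the lattice point
problem for hyperbolic $n$-space can be as large as $X^{n-2}$. We determine,
for large $n$, exactly when this happens in mean square. The remainder has
order $X^{n-2}$ if the lattice is arithmetic of simplest type and both base
points are rational, and it is $o(X^{n-2})$ in every other case.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{LP}, Lax and Phillips counted the points of a lattice orbit in a
large ball of hyperbolic $n$-space, extending work of Selberg on the plane.
If $X$ is the hyperbolic cosine of the radius, the count has order $X^{n-1}$,
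and their remainder, with a logarithm removed by Levitan \cite{Lev}, is
$O(X^{n-2+2/(n+1)})$. For $n=2$ one expects square-root cancellation, and
Chamizo \cite{Cha} proved it in mean square by means of a spectral large
sieve. That method loses a power of $X$ once $n\ge3$; see \cite{Kat} for a
discussion and for lower bounds.

In higher dimensions the loss is partly real. Phillips and Rudnick \cite{PR}
noticed that for the integral orthogonal group and a suitable base point, the
counting function jumps only at integers, so that the remainder is
$\Omega(X^{n-2})$. On the other hand, Chatzakos and Dimakis \cite{CD} have
recently obtained the bound $O(X^{(n-1)/2+\varepsilon})$ for cocompact
lattices and almost all pairs of base points. As they point out, their method
says nothing about a prescribed pair or about the diagonal. It remains to
decide how large the mean square can be, and which lattices and points behave
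like the example of Phillips and Rudnick. We answer both questions for
large $n$.

To state the result, put $d=n+1$ and
$\ip xy=x_0y_0-x_1y_1-\dots-x_ny_n$, and let
$\H^n=\{x\in\R^d:\ip xx=1,\ x_0>0\}$, so that $\ip xy=\cosh\dist(x,y)$ on
$\H^n$. Let $\Gamma$ be a lattice in $G=\SO^+(1,n)$, cocompact or not, fix
$z,w\in\H^n$, and set
\[
N(X)=\#\{\gamma\in\Gamma:\ip z{\gamma w}\le X\}.
\]
Below $(n-1)^2/4$, the spectrum of the Laplacian on $\Gamma\backslash\H^n$
consists of finitely many eigenvalues $s_j(n-1-s_j)$, where
$n-1=s_0>s_1\ge\dots>\frac{n-1}2$; see \cite{LP}. Let $\varphi_j$ be
corresponding real orthonormal eigenfunctions. The main term is
\[
M(X)=\sum_jc(s_j)\varphi_j(z)\varphi_j(w)X^{s_j},\qquad
c(s)=2^s\pi^{\frac{n-1}2}\frac{\Gamma(s-\frac{n-1}2)}{\Gamma(s+1)},
\]
and we measure the remainder by
\[
E_k(X)=\left(\frac1X\int_X^{2X}|N(Y)-M(Y)|^k\,dY\right)^{1/k}.
\]

\begin{definition}
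A point $z\in\H^n$ is \emph{rational} for $\Gamma$ if there are a totally real
number field $F\subset\R$ and a $d$-dimensional $F$-subspace $V\subset\R^d$,
containing $z$ and spanning $\R^d$ over $\R$, such that
\begin{enumerate}
\item the form $\ip\cdot\cdot$ is $F$-valued on $V$, and becomes definite under
every embedding $F\to\R$ other than the identity;
\item a subgroup of finite index in $\Gamma$ preserves a full $\Z$-lattice
in $V$.
\end{enumerate}
\end{definition}
Thus rational points exist precisely when $\Gamma$ is an arithmetic group of
simplest type.

\begin{theorem}\label{th:main}
There is an absolute constant $c_0>0$ with the following property. Let
$1\le k\le c_0n$. If $z$ and $w$ are both rational for $\Gamma$, then
\[
E_k(X)\asymp X^{n-2}\quad\text{as }X\to\infty.
\]
In every other case, and in particular whenever $\Gamma$ is not arithmetic,
\[
E_k(X)=o(X^{n-2}).
\]
\end{theorem}

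Consequently, arithmeticity can be detected from the set of distances.
\begin{corollary}\label{cor:dist}
Let $n\ge1/c_0$, and let $D(X)$ be the number of distinct values
$\ip z{\gamma w}\le X$. If $z$ and $w$ are both rational then $D(X)\asymp X$.
Otherwise $D(X)/X\to\infty$, and for each fixed $h>0$ we have
$N(Y+h)-N(Y)\sim hM'(Y)$ for $Y\in[X,2X]$ outside a set of measure $o(X)$.
\end{corollary}

\begin{remarks}\
\begin{enumerate}
\item The theorem is empty for small $n$, and it concerns averages over the
radius only. The constant $c_0$ is effective, but we have not computed it. The
proof gives no rate in the $o$-estimate.
\item The closest precedent is Euclidean. Bentkus and G\"otze \cite{BG1,BG2}
showed that the lattice point remainder for an ellipsoid of radius $r$ in
dimension $n\ge9$ is $O(r^{n-2})$, and is $o(r^{n-2})$ exactly when the
ellipsoid is irrational. G\"otze \cite{Got} extended this to $n\ge5$. The key
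fact in \cite{BG1,BG2} is that two frequencies at which a theta sum is large
are either very close or well separated. Lemma~\ref{lem:sep} below is modelled
on that principle. An orbit of $\Gamma$ has no additive structure to begin
with, so we extract it with the Balog--Szemer\'edi--Gowers theorem, applied to
measures as in \cite{BGam}.
\item Proposition~\ref{prop:bil}(a) contains a sharp bound for the additive
energy of a separated set near the light cone. Up to a factor $Q^\varepsilon$,
such energy bounds follow from the decoupling theorem of Bourgain and Demeter
\cite{BD}. We cannot afford that factor, and give a different argument.
\item Corollary~\ref{cor:dist} is an analogue for distances of the conjectures
of Sarnak \cite{Sar} and Schmutz \cite{Sch} on the trace sets of Fuchsian
groups. The principle behind Section~\ref{sec:rigid}, that additive structure
together with expanding symmetries forces bounded Galois conjugates, goes back
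to Meyer \cite{Mey}.
\end{enumerate}
\end{remarks}

Section~\ref{sec:smooth} evaluates a heavily smoothed count by spectral
theory. What remains is governed by sums of $e(\alpha\ip pq)$, where $p$ and
$q$ are the ends of a long geodesic segment, viewed from near its midpoint. In
Section~\ref{sec:bil} we show that such sums are rarely large, for arbitrary
separated sets of points. In Section~\ref{sec:rigid} we show that for an orbit
they are uniformly small when $|\alpha|\asymp1$, unless the orbit is rational.
The results are combined in Section~\ref{sec:proof}. Appendix~\ref{app:tools}
collects the general tools that we use.

Throughout, $e(t)=e^{2\pi it}$ and $\hat f(\alpha)=\int f(y)e(-\alpha y)\,dy$.
We write $|x|$ for the Euclidean norm, $B(x,\rho)$ for a closed Euclidean ball,
and $A^{[j]}$ for the $j$-fold sumset of $A$. We put $o=(1,0,\dots,0)$, so that
$g\in G$ has operator norm $\|g\|=\|g^{-1}\|=e^{\dist(o,go)}$. Implied
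constants may depend on $n$, but the letter $C$ always denotes an
\emph{absolute} constant, not necessarily the same at each occurrence. We
assume that $n$ exceeds a suitable absolute constant.

\section{An asymptotic for the smoothed count}\label{sec:smooth}
Let $\m=\sum_\gamma\delta_{\ip z{\gamma w}}$ and $u=1_{[0,\infty)}$, so that
$N=u*\m$. Fix a real even Schwartz function $\psi$ such that $\hat\psi=1$ on
$[-\frac12,\frac12]$ and $\hat\psi=0$ outside $[-1,1]$. Put
$u_h(y)=\int u(y-ht)\psi(t)\,dt$. Then
\begin{equation}\label{eq:tail}
u(y)-u_h(y)\ll_j(1+|y|/h)^{-j}\quad\text{for every }j.
\end{equation}

\begin{proposition}\label{prop:smooth}
Let $H=X^{9/10}$. Uniformly for $Y\in[X,2X]$, we have
\[
(u_H*\m)(Y)=M(Y)+o(X^{n-2}).
\]
\end{proposition}
\begin{proof}
Let $\kappa(y)=u_H(Y-y)$, and let $\cL$ be the non-negative Laplacian. By
Selberg's theory of point-pair invariants,
$\sum_\gamma\kappa(\ip z{\gamma w})$ is the kernel of $h(\cL)$, where
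$h(s(n-1-s))=\int_1^\infty\kappa(y)a_s(y)\,dy$ and
\[
a_s(y)=\vol(S^{n-2})(y^2-1)^{\frac{n-2}2}
\int_{-1}^1\bigl(y+t\sqrt{y^2-1}\bigr)^{s-n+1}(1-t^2)^{\frac{n-3}2}\,dt.
\]
If $n-2\le s\le n-1$ then
$\int_{-1}^1(1+vt)^{s-n+1}(1-t^2)^{(n-3)/2}\,dt$ is a $C^1$ function of
$v\in[0,1]$. Evaluating it at $v=1$ gives $a_s(y)=sc(s)y^{s-1}+O(y^{s-3})$.
All moments of $\psi$ of positive order vanish, so Taylor's theorem yields
$h(s(n-1-s))=c(s)Y^s+O(X^{s-2})$. If $\frac{n-1}2<s<n-2$ then
$a_s(y)\ll y^{s-1}$, and both $h(s(n-1-s))$ and $c(s)Y^s$ are $o(X^{n-2})$.

On the rest of the spectrum we have $\Re s=\frac{n-1}2$, and
$a_s(y)\ll y^{(n-3)/2}\log 2y$ uniformly. On radial functions, $\cL$ acts as
$-(y^2-1)\partial_y^2-ny\partial_y$. Hence
$(1+\cL)^n\kappa\ll_jX^{n/5}(1+y/X)^{-j}$, and
\[
(1+\lambda)^nh(\lambda)\ll X^{\frac n5+\frac{n-1}2}\log X=o(X^{n-2})
\quad\text{for }\lambda\ge(n-1)^2/4.
\]
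By the Sobolev inequality, $(1+\cL)^{-n/2}\delta_z$ and
$(1+\cL)^{-n/2}\delta_w$ lie in $L^2(\Gamma\backslash\H^n)$. The spectral
theorem now shows that this part of the spectrum contributes $o(X^{n-2})$.
\end{proof}

\section{Upper bounds for bilinear sums}\label{sec:bil}
Fix $\delta>0$ and $\Delta\ge1$. In this section, implied constants depend only
on $n$, $\delta$ and $\Delta$. For $Q\ge2$, call a set $P\subset\H^n$
\emph{admissible} if $Q\le p_0\le2Q$ for all $p\in P$, and distinct points of
$P$ are at hyperbolic distance at least $\delta$. Then $|p|\le3Q$ on $P$.
Points of $P$ whose directions from $o$ lie in a cap of angle $1/Q$ are a
bounded distance apart, so there are $O(1)$ of them. We may therefore fix
$c_1=c_1(n,\delta)>0$ so that $\mu_P=c_1Q^{1-n}\sum_{p\in P}\delta_p$ always has
mass at most $1$, and we have
\begin{equation}\label{eq:ball}
\mu_P(B(x,\rho))\ll(\rho/Q)^{n-1}\quad\text{for }\rho\ge1.
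\end{equation}
Write $\nu_P=\mu_P^{*5}$ for the five-fold additive convolution. For admissible
$P$ and $P'$ with the same $Q$, define
\[
S_{P,P'}(\alpha)=\sup_{|f|,|g|\le1}
\left|\iint f(p)g(q)e(\alpha\ip pq)\,d\mu_P(p)\,d\mu_{P'}(q)\right|,\qquad
\theta(\alpha)=\max\left(|\alpha|,\frac1{|\alpha|Q^2}\right).
\]

\begin{proposition}\label{prop:bil}
For all admissible $P$ and $P'$, the following hold.
\begin{enumerate}
\item[(a)] Uniformly for $x\in\R^d$ and $s\in\R$,
\[
\mu_P^{*4}\{v:|\ip{v-x}{v-x}-s|\le1\}\ll Q^{-2}
\quad\text{and}\quad\nu_P(B(x,1/Q))\ll Q^{-d}.
\]
\item[(b)] $S_{P,P'}(\alpha)\ll\theta(\alpha)^{(n-1)/50}$.
\item[(c)] For $0<\eta\le1$, we have
$\meas\{|\alpha|\le\Delta:S_{P,P'}(\alpha)>\eta\}\ll\eta^{-1-C/n}Q^{-2}$.
\end{enumerate}
\end{proposition}

We first prove everything in terms of the quantity
\[
K(P)=1+Q^2\sup_{x,s}\mu_P^{*4}\{v:|\ip{v-x}{v-x}-s|\le1\},
\]
which is finite and does not increase on passing to a subset. The resulting
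estimates will then show that $K(P)$ is bounded. Put $K=\max(K(P),K(P'))$.

\subsection{A pointwise bound}
For a positive measure $\nu$ on $\R^d$, let
$\Col_\rho(\nu)=\int\nu(B(x,\rho))\,d\nu(x)$. This is comparable to the sum of
the squared masses of the cubes in a grid of side $\rho$, so by
Cauchy--Schwarz,
\begin{equation}\label{eq:col}
\Col_{t\rho}(\nu)\ll(1+t)^d\Col_\rho(\nu).
\end{equation}
Applying H\"older's inequality first in $p$ and then in the other variable, we
get
\begin{equation}\label{eq:holder}
S_{P,P'}(\alpha)^{5j}\le\sup_{|f|,|g|\le1}
\left|\iint f(x)g(y)e(\alpha\ip xy)\,d\mu_P^{*j}(x)\,d\nu_{P'}(y)\right|.
\end{equation}
Hence, for $j\le10$ and $|\alpha|\ge Q^{-2}$, the double large sieve
(Theorem~\ref{th:dls}) gives
\begin{equation}\label{eq:dls}
S_{P,P'}(\alpha)^{10j}\ll(|\alpha|Q^2)^d\Col_\rho(\mu_P^{*j})
\Col_\rho(\nu_{P'}),\qquad\rho=\frac1{|\alpha|Q}.
\end{equation}

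\begin{lemma}\label{lem:point}
Let $\cN(\rho)=(Q/\rho)\min(Q,Q/\rho)^{n-1}$. Then
\begin{align}
\nu_P(B(x,\rho))&\ll K/\cN(\rho)\quad\text{for }1/Q\le\rho\le Q,
\label{eq:nonconc}\\
S_{P,P'}(\alpha)^{50}&\ll K^2\theta(\alpha)^{n-1}.\label{eq:decay}
\end{align}
\end{lemma}
\begin{proof}
If $p\in P$ and $v+p\in B(x,\rho)$ then $\ip{v-x}{v-x}=1+O(\rho Q)$. The set of
such $v$ has $\mu_P^{*4}$-measure $O(K\rho/Q)$. For each $v$, the possible $p$
have measure $O(\min(Q,Q/\rho)^{1-n})$, by \eqref{eq:ball}. This proves
\eqref{eq:nonconc}. The bound \eqref{eq:decay} is trivial unless
$T=|\alpha|Q^2$ lies in $[1,Q^2]$. In that case \eqref{eq:dls} with $j=5$ gives
\[
S_{P,P'}(\alpha)^{50}\ll K^2T^{d-2}\min(Q,T)^{2-2n}=K^2\theta(\alpha)^{n-1}.
\qedhere
\]
\end{proof}

\subsection{Atoms}
Fix $\eta\in(0,1]$ and put $L=K/\eta$. We write $a\lesssim b$ if $a\ll L^Cb$.
Let
\[
\cR=\{\alpha:1/Q\le|\alpha|\le\Delta,\ S_{P,P'}(\alpha)>\eta\}.
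\]
Since $d\le2(n-1)$, it follows from \eqref{eq:decay} that
\begin{equation}\label{eq:alpha}
|\alpha|^{\pm d}\lesssim1\quad\text{for }\alpha\in\cR.
\end{equation}

\begin{lemma}\label{lem:atom}
Suppose that $P_0\subset P$ and $S_{P_0,P'}(\alpha)>\eta$ for some
$\alpha\in\cR$. Then there are a set $A\subset P_0$ with $\mu_P(A)\gtrsim1$ and
a compact symmetric set $\Lambda\supset A-A$ such that
\[
B(0,1/Q)\subset\Lambda\subset B(0,O(Q))\quad\text{and}\quad
\vol(\Lambda^{[j]})\ll_jL^{Cj}\text{ for all }j.
\]
\end{lemma}
We call a subset $A$ of $P$ or $P'$ with these properties an \emph{atom}.
\begin{proof}
For $a\in\Z^d$, let $f(a)=\nu_{P_0}(Q^{-1}(a+[0,1)^d))$. Then $\|f\|_1\le1$, and
$\|f\|_\infty\lesssim Q^{-d}$ by \eqref{eq:nonconc}. We apply \eqref{eq:dls} to
$P_0$ and $P'$ with $j=10$. By \eqref{eq:col} and \eqref{eq:alpha} we may replace
$\rho$ by $1/Q$, and we obtain
\[
\|f*f\|_2^2\gg\Col_{1/Q}(\nu_{P_0}*\nu_{P_0})\gtrsim Q^{-d}.
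\]
Let $\Sigma=\{a:f(a)\ge\lambda Q^{-d}\}$. Replacing $f$ by $f1_\Sigma$ changes
$\|f*f\|_2$ by at most $2(\lambda Q^{-d})^{1/2}$. So for a suitable
$\lambda\gtrsim1$ we have $|\Sigma|\lesssim Q^d$ and
$\|1_\Sigma*1_\Sigma\|_2^2\gtrsim Q^{3d}$. Theorem~\ref{th:bsg} provides
$\Sigma'\subset\Sigma$ with $|\Sigma'|\gtrsim Q^d$ and
$|(\Sigma'-\Sigma')^{[j]}|\ll_jL^{Cj}Q^d$.

The set $Q^{-1}(\Sigma'+[0,1)^d)$ has $\nu_{P_0}$-measure $\gtrsim1$. Fixing four
of the five summands, we find a translate of it that meets $P_0$ in a set $A$
with $\mu_P(A)\gtrsim1$. Take $\Lambda=Q^{-1}(\Sigma'-\Sigma'+[-1,1]^d)$.
\end{proof}

\subsection{Separation of frequencies}
The next lemma is where we gain from the dimension.
\begin{lemma}\label{lem:sep}
Let $A\subset P$ and $A'\subset P'$ be atoms. Suppose that $S_{A,A'}$ exceeds
$\eta\mu_P(A)\mu_{P'}(A')$ at two points $\alpha,\beta\in\cR$. Then
$\theta(\beta-\alpha)\gg L^{-C/n}$.
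\end{lemma}
\begin{proof}
Let $\Lambda$ and $\Lambda'$ be the sets attached to $A$ and $A'$. By
\eqref{eq:holder} and Cauchy--Schwarz, there is a function $g$ with $|g|\le1$
such that $G_0(x)=\int g(y)e(\alpha\ip xy)\,d\nu_{A'}(y)$ satisfies
$\int|G_0|^2\,d\nu_A\gtrsim1$. Let $\omega_0$ be the uniform probability density
on $B(0,1/(100\Delta Q))$. Then $\int\omega_0(x)e(-\alpha\ip xy)\,dx\ge\frac12$
for $|y|\le15Q$. Dividing $g(y)$ by this integral, we may write
$G_0=G_\alpha*\omega_0$, where $G_\alpha$ has the same form as $G_0$ with
coefficients bounded by $2$. Now $|G_0|^2\le|G_\alpha|^2*\omega_0$, and the
function $\nu_A*\omega_0$ is $O(K)$ and supported in a translate
$Z\subset B(0,O(Q))$ of $\Lambda^{[6]}$. Thus $\int_Z|G_\alpha|^2\gtrsim1$. We
construct $G_\beta$ in the same way.

Since $\vol(Z-Z)\lesssim1$, averaging over $t\in Z-Z$ produces a $t$ with
\[
\int_Z|G_\alpha(x)G_\beta(x-t)|^2\,dx\gtrsim1.
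\]
Let $\omega$ be the image of $\nu_{A'}\times\nu_{A'}$ under
$(y,y')\mapsto\alpha y+\beta y'$. The product $G_\alpha(x)G_\beta(x-t)$ is the
integral of $e(\ip x\cdot)$ against a complex measure dominated by $4\omega$.
Majorize $1_Z$ by a non-negative function of integral $O(Q^d)$ whose Fourier
transform is supported in $B(0,1/Q)$, and expand the square. This gives
$\Col_{1/Q}(\omega)\gtrsim Q^{-d}$, so $\omega(B(v,1/Q))\gtrsim Q^{-d}$ for
some $v$.

Put $\Sigma=A'^{[5]}$, the support of $\nu_{A'}$. For each $y$, the set of $y'$
with $\alpha y+\beta y'\in B(v,1/Q)$ has measure $\lesssim Q^{-d}$, by
\eqref{eq:nonconc} and \eqref{eq:alpha}. Hence
\[
\Sigma_1=\{y\in\Sigma:\alpha y\in B(v,1/Q)-\beta\Sigma\}
\]
has $\nu_{A'}$-measure $\gtrsim1$. By the same two estimates,
$\alpha(\Sigma_1+B(0,1/Q))$ has volume $\gtrsim1$. This set lies in a translate
of $\alpha\Lambda'^{[6]}$, and is covered by $\lesssim1$ translates of
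$\beta\Lambda'^{[6]}$. So there is a compact set $Z_1$ of volume $\gtrsim1$ lying
in a single translate of each. For compact sets $U_1$ and $U_2$ we have
$1_{U_1-Z_1}*1_{Z_1+U_2}\ge\vol Z_1$ on $U_1+U_2$, which gives Ruzsa's
inequality
\[
\vol(U_1+U_2)\vol(Z_1)\le\vol(U_1-Z_1)\vol(Z_1+U_2).
\]
We deduce that $\vol(\alpha\Lambda'^{[11]}+\beta\Lambda'^{[5]})\lesssim1$.

Let $\tau=\beta-\alpha$. A translate of the last set contains
$\alpha\Sigma+\tau\Sigma+\alpha B(0,1/Q)$. Therefore every $1/Q$-separated subset
of $\alpha\Sigma+\tau\Sigma$ has $\lesssim Q^d$ elements.

We may assume that $\rho=|\tau|Q$ lies in $[1/Q,Q]$, since otherwise
$\theta(\tau)\ge1$. By \eqref{eq:nonconc}, $\tau\Sigma$ contains
$\gtrsim\cN(1/\rho)$ points that are $1/Q$-separated, and they lie in
$B(0,15\rho)$. By \eqref{eq:nonconc} and \eqref{eq:alpha}, $\alpha\Sigma$ contains
$\gtrsim\cN(\rho)$ points that are $40\rho$-separated. The pairwise sums are
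$1/Q$-separated, so
\[
Q^d\gtrsim\cN(\rho)\cN(1/\rho)=Q^d\theta(\tau)^{1-n}.
\]
The lemma follows on taking $(n-1)$th roots.
\end{proof}

\begin{lemma}\label{lem:res}
There are Borel sets $\cA(p,q)\subset[-\Delta,\Delta]$, for $(p,q)\in P\times P'$,
each of measure $O(L^{C/n}Q^{-2})$, such that
\[
\left|\iint_{\alpha\notin\cA(p,q)}f(p)g(q)e(\alpha\ip pq)
\,d\mu_P(p)\,d\mu_{P'}(q)\right|\le3\eta
\]
whenever $|\alpha|\le\Delta$ and $|f|,|g|\le1$.
\end{lemma}
\begin{proof}
Using Lemma~\ref{lem:atom}, remove atoms $A_1,A_2,\dots$ from $P$ until the
remainder $P_0$ satisfies $S_{P_0,P'}\le\eta$ on $\cR$. Likewise, split $P'$ into
atoms $A'_j$ and a remainder $P'_0$ with $S_{P,P'_0}\le\eta$ on $\cR$. Put
\begin{align*}
\cA_0&=\{|\alpha|<1/Q:S_{P,P'}(\alpha)>\eta\},\\
\cA_{ij}&=\{\alpha\in\cR:S_{A_i,A'_j}(\alpha)>\eta\mu_P(A_i)\mu_{P'}(A'_j)\}.
\end{align*}
The first set has acceptable measure by \eqref{eq:decay}. By
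Lemma~\ref{lem:sep}, there is an $\varepsilon\in(0,1]$ with
$\varepsilon\gg L^{-C/n}$ such that two points of $\cA_{ij}$ less than
$\varepsilon$ apart are at most $\varepsilon^{-1}Q^{-2}$ apart. Hence
$\meas\cA_{ij}\ll\varepsilon^{-2}Q^{-2}$.

Let $\cA(p,q)=\cA_0\cup\cA_{ij}$ on $A_i\times A'_j$, and $\cA(p,q)=\cA_0$
elsewhere. If $\alpha\in\cA_0$, the integral is empty. If
$\alpha\notin\cA_0\cup\cR$, it is at most $S_{P,P'}(\alpha)\le\eta$. If
$\alpha\in\cR$, the two remainders contribute at most $\eta$ each, and the pairs
of atoms with $\alpha\notin\cA_{ij}$ contribute at most $\eta$ in total.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bil}}
Let $\varpi(\alpha)$ be the $\mu_P\times\mu_{P'}$-measure of the set of $(p,q)$
with $\alpha\in\cA(p,q)$. Then
\begin{equation}\label{eq:varpi}
\int\varpi(\alpha)\,d\alpha\ll(K/\eta)^{C/n}Q^{-2}.
\end{equation}
First take $P'=P$, fix $x\in\R^d$, and consider
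\[
\Psi(\alpha)=\int e\bigl(\tfrac12\alpha\ip{v-x}{v-x}\bigr)\,d\mu_P^{*4}(v),
\qquad v=p_1+p_2+p_3+p_4.
\]
For fixed $p_3$ and $p_4$, the integrand has the form
$f(p_1)g(p_2)e(\alpha\ip{p_1}{p_2})$. So for $|\alpha|\le1$ we may impose the
condition $\alpha\in\cA(p_1,p_2)$ at a cost of $3\eta$. Fixing $p_1$ and $p_2$, we
may then impose $\alpha\in\cA(p_3,p_4)$ at the same cost. Thus
$|\Psi|\le6\eta+\varpi^2$, and \eqref{eq:varpi} gives
\[
\meas\{|\alpha|\le1:|\Psi(\alpha)|>7\eta\}\ll\eta^{-1/2}(K/\eta)^{C/n}Q^{-2}.
\]
Integrating over $\eta$, we get $\int_{-1}^1|\Psi|\ll K^{C/n}Q^{-2}$. On the other
hand, majorizing an interval by a multiple of the Fej\'er kernel shows that
$K\ll1+Q^2\sup_x\int_{-1}^1|\Psi|$. Hence $K\ll K^{C/n}$, and so $K(P)\ll1$ for
every admissible $P$.

Parts (a) and (b) now follow from Lemma~\ref{lem:point}. For general $P$ and $P'$,
Lemma~\ref{lem:res} gives $S_{P,P'}\le3\eta+\varpi$. So $\varpi>\eta$ wherever
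$S_{P,P'}>4\eta$, and (c) follows from \eqref{eq:varpi}.\qed

\section{A criterion for rationality}\label{sec:rigid}
The sets $P_Q=\{p\in\Gamma z:Q\le p_0\le2Q\}$ are admissible for some fixed
$\delta$.

\begin{proposition}\label{prop:rigid}
Fix $\eta>0$ and $\Delta\ge1$. Suppose that for a sequence of $Q\to\infty$ there
are admissible sets $P'_Q$ and numbers $\alpha_Q$ such that
$\Delta^{-1}\le|\alpha_Q|\le\Delta$ and $S_{P_Q,P'_Q}(\alpha_Q)>\eta$. Then $z$ is
rational for $\Gamma$.
\end{proposition}

We will place a positive proportion of the orbit in a generalized arithmetic
progression, and then show that a subgroup of finite index acts on its
coordinates by integer matrices. Implied constants may now depend on $\Gamma$, $z$
and $\eta$ as well. Since $K\ll1$, Lemma~\ref{lem:atom} supplies sets
$A_Q\subset P_Q$ and $\Lambda_Q\supset B(0,1/Q)$ with
\begin{equation}\label{eq:AQ}
|A_Q|\gg Q^{n-1},\qquad A_Q-A_Q\subset\Lambda_Q=-\Lambda_Q,\qquad
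\vol(\Lambda_Q^{[j]})\ll_j1.
\end{equation}
Also, Proposition~\ref{prop:bil}(a), applied in a dyadic shell, shows that
\begin{equation}\label{eq:five}
|A^{[5]}|\gg R^d\quad\text{if }A\subset\Gamma z,\ |A|\gg R^{n-1}
\text{ and }|p|\asymp R\text{ on }A.
\end{equation}

\subsection{Sets with small sumset}
\begin{lemma}\label{lem:shadow}
For each $\varepsilon>0$ there is a $b\ge1$ with the following property. Let
$\Gamma(m)=\{\gamma\in\Gamma:m/b\le\|\gamma\|\le bm\}$. If $b\le m\le Q$, then all
but $\varepsilon Q^{n-1}$ points of $P_Q$ can be written as $\gamma p'$ with
$\gamma\in\Gamma(m)$ and $|p'|\le bQ/m$.
\end{lemma}
\begin{proof}
Large spheres equidistribute in $\Gamma\backslash\H^n$ \cite{EM}. So, given
$\varepsilon'>0$, there is a $b_0$ such that for large $m$, all but a proportion
$\varepsilon'$ of the sphere of radius $\log m$ about $o$ lies within distance
$b_0$ of $\Gamma o$. For $p\in P_Q$, let $x(p)$ be the point where the segment from
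$o$ to $p$ meets this sphere. If $\dist(x(p),\Gamma o)>b_0+1$, then a cap of angle
$\asymp1/Q$ about $x(p)$ lies in the exceptional part. These caps have bounded
overlap, so there are $O(\varepsilon'Q^{n-1})$ such $p$. For any other $p$, take
$\gamma$ with $\dist(x(p),\gamma o)\le b_0+1$.
\end{proof}

Note that $|p'|\asymp Q/m$ in such a factorization. As with \eqref{eq:ball}, the
number of $\gamma\in\Gamma(m)$ for which the direction of $\gamma o$ lies in a given
cap of angle $\vartheta$ is
\begin{equation}\label{eq:cap}
O\bigl((1+m\vartheta)^{n-1}\bigr).
\end{equation}
The same holds for $\gamma^{-1}o$. In particular, $|\Gamma(m)|\ll m^{n-1}$.

The structure in \eqref{eq:AQ} is only accurate to within $1/Q$. We make it exact
by looking at small pieces of $A_Q$.

\begin{lemma}\label{lem:exact}
For a sequence of $R\to\infty$, there are sets $A\subset P_R$ with $|A|\gg R^{n-1}$
and $|A^{[10]}|\ll R^d$.
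\end{lemma}
\begin{proof}
Fix a large $R_0$, let $Q$ be large in terms of $R_0$, and put $m=Q/R_0$. Implied
constants are independent of $R_0$ unless indicated. For $\gamma\in\Gamma(m)$, let
$A_\gamma=\{p'\in\gamma^{-1}A_Q:|p'|\le bR_0\}$. Then $|A_\gamma|\ll R_0^{n-1}$, while
$\sum_\gamma|A_\gamma|\gg Q^{n-1}$ by Lemma~\ref{lem:shadow} with $\varepsilon$ small.
So $|A_\gamma|\gg R_0^{n-1}$ for $\gg m^{n-1}$ elements $\gamma$.

Let $Z$ be the union of the balls $B(\gamma v,1/Q)$, for $\gamma\in\Gamma(m)$ and
$v\in A_\gamma^{[10]}$. It lies in a translate of $\Lambda_Q^{[11]}$. Since
$\ip{\gamma v}{\gamma v}=\ip vv$, we have $\ip yy\ll R_0^2$ for all $y\in Z$.
Proposition~\ref{prop:bil}(a) therefore gives
\begin{equation}\label{eq:volZ}
\vol Z\ll\int_{\R^d}\mu_{A_Q}^{*4}(Z+x)\,dx
\ll\vol(\Lambda_Q^{[15]})R_0^2Q^{-2}\ll R_0^2Q^{-2}.
\end{equation}

We claim that the balls have bounded overlap once $O_{R_0}(1)$ elements $\gamma$ are
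discarded. Since $|v|\ll R_0$ and $|\gamma v|\ge Q$, the Cartan decomposition of
$\gamma$ shows that the directions of $\gamma v$ and $\gamma o$ differ by $O(1/m)$. By
\eqref{eq:cap}, only $O(1)$ elements $\gamma$ give a ball containing any one point.
Next, suppose that two balls with the same $\gamma$ meet. Then $|\gamma v'|\le2/Q$,
where $v'\ne0$ lies in a finite set independent of $Q$. For large $Q$ this forces
$\ip{v'}{v'}=0$. Also $|\ip{\gamma^{-1}o}{v'}|\le2/Q$, so the direction of
$\gamma^{-1}o$ is within $O_{R_0}(1/m)$ of that of $\pm v'$. The claim follows from
\eqref{eq:cap}.

By \eqref{eq:volZ}, the remaining $\gamma$ satisfy
$\sum_\gamma|A_\gamma^{[10]}|\ll Q^{d-2}R_0^2=m^{n-1}R_0^d$. Hence one of them has both
$|A_\gamma|\gg R_0^{n-1}$ and $|A_\gamma^{[10]}|\ll R_0^d$. Take $A=A_\gamma\cap P_R$ for
a suitable $R\asymp R_0$.
\end{proof}

\subsection{A system of coordinates}
From now on, limits are taken as $R\to\infty$, and we pass to subsequences freely.
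By a diagonal argument we may do so countably many times.

\begin{lemma}\label{lem:gap}
There is a fixed $D$ such that, for a sequence of $R\to\infty$, we can find
$A\subset P_R$ with $|A|\gg R^{n-1}$, a box $\Pi=\prod_{i=1}^D[-\ell_i,\ell_i]$ with
$\ell_i\in\Z_{>0}$, and a linear map $\iota:\R^D\to\R^d$, satisfying
\begin{enumerate}
\item[(i)] $\vol\Pi\ll R^d$ and $A-A\subset\iota(\Pi\cap\Z^D)$;
\item[(ii)] $\ell_i\to\infty$ for each $i$;
\item[(iii)] for each fixed $j$, $\iota$ is injective on $j\Pi\cap\Z^D$ once $R$ is
large.
\end{enumerate}
\end{lemma}
\begin{proof}
For the sets of Lemma~\ref{lem:exact}, $A^{[5]}$ has bounded doubling by
\eqref{eq:five}. So Freiman's theorem (Theorem~\ref{th:freiman}) gives a sequence
satisfying (i). Choose such a sequence with $D$ minimal.

If some $\ell_i$ were bounded on a subsequence, we could eliminate the $i$th
coordinate by passing to a positive proportion of $A$ and doubling the box. So (ii)
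holds. If (iii) fails, then along a subsequence $\iota$ kills a primitive vector
$x\in2j\Pi\cap\Z^D$, and so factors through $\R^D/\R x$. Every point of the lattice
$\Z^D/\Z x$ in the image of $\Pi$ lifts to $(j+1)\Pi\cap\Z^D$, so there are $O(R^d)$
such points. By Theorem~\ref{th:john} they lie in a progression of rank at most $D-1$
and size $O(R^d)$, contrary to minimality.
\end{proof}

For a non-empty $A'\subset A$, choose $v_0\in A'^{[5]}$ and put
\[
\Sigma(A')=\{x\in5\Pi\cap\Z^D:\iota(x)\in A'^{[5]}-v_0\}.
\]
By (i) and (iii), $|\Sigma(A')|=|A'^{[5]}|$. In view of \eqref{eq:five},
Lemma~\ref{lem:box} applies to $\Sigma(A)$, and shows that $|\iota(x)|\ll R$ on $\Pi$.
Let $J$ be the diagonal matrix with entries $\ell_i$. We may then assume that
\[
\pi=\lim R^{-1}\iota J:\R^D\to\R^d
\]
exists. It is non-zero, because $A$ has diameter $\gg R$ by \eqref{eq:ball}.

Say that a sequence of matrices $T_R\in\Mat_D(\Q)$ \emph{represents} $g\in\Gamma$ if
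$g\iota=\iota T_R$ for large $R$, the $T_R$ have bounded denominators, and the matrices
$J^{-1}T_RJ$ are bounded. The bounds may depend on $g$. By (iii), two such sequences
agree for large $R$, and we denote either by $T_R(g)$. The $g$ for which both $g$ and
$g^{-1}$ are represented form a subgroup $\Gamma_0$. For $g,g'\in\Gamma_0$ we have
$T_R(gg')=T_R(g)T_R(g')$ when $R$ is large. We may assume that
$T(g)=\lim J^{-1}T_R(g)J$ exists for every $g\in\Gamma_0$. Then $T$ is a representation
of $\Gamma_0$ with $\pi T(g)=g\pi$, so it preserves $U=\ker\pi$.

\subsection{The action of $\Gamma$}
Call a set $\cG\subset\Gamma$ \emph{large} if
\[
\limsup_{t\to\infty}t^{1-n}\#\{g\in\cG:\|g\|\le t\}>0.
\]

\begin{lemma}\label{lem:action}
The map $\pi$ is surjective. Moreover, there is a large set
$\cG=\cG^{-1}\subset\Gamma_0$ such that, for $g\in\cG$ and $R$ large in terms of $g$,
\[
\bigl[\Z^D:\Z^D\cap T_R(g)^{-1}\Z^D\bigr]\cdot\max\bigl(1,\|T(g)|_U\|\bigr)\ll1,
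\]
with an implied constant independent of $g$.
\end{lemma}
\begin{proof}
Fix a large integer $m$. Implied constants will not depend on it. For
$\gamma\in\Gamma(m)$, now let $A_\gamma=\{p'\in\gamma^{-1}A:|p'|\le bR/m\}$. These sets
lie in a common set of $O((R/m)^{n-1})$ points. By Lemma~\ref{lem:shadow}, with a new
choice of $\varepsilon$ and $b$, we have $\sum_\gamma|A_\gamma|\gg R^{n-1}$. By
Cauchy--Schwarz, there are $\gg m^{2n-2}$ pairs $(\gamma_1,\gamma_2)$ with
\[
|A_{\gamma_1}\cap A_{\gamma_2}|\gg(R/m)^{n-1}.
\]
We may assume that, for each $m$, the set of these pairs is independent of $R$ once $R$
is large.

If $\|\gamma_2\gamma_1^{-1}\|\le\varepsilon_1m^2$, then the directions of
$\gamma_1^{-1}o$ and $\gamma_2^{-1}o$ differ by $O(\sqrt{\varepsilon_1})$. For a small
fixed $\varepsilon_1$, this accounts for at most half of the pairs, by \eqref{eq:cap},
and we discard those. For the others, put $g=\gamma_2\gamma_1^{-1}$. Then
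\[
\dist(o,\gamma_2o)+\dist(\gamma_2o,go)\le\dist(o,go)+O(1),
\]
and both terms on the left are $\log m+O(1)$. So $\gamma_2o$ is within $O(1)$ of the
midpoint of $o$ and $go$, and each $g$ arises from $O(1)$ pairs. Hence the set $\cG$ of
all $g$ obtained in this way, as $m$ varies, is large. It is closed under inversion.

Fix $g=\gamma_2\gamma_1^{-1}\in\cG$. Let $A'=\gamma_1(A_{\gamma_1}\cap A_{\gamma_2})$ and
$\Sigma=\Sigma(A')$. Both $A'$ and $gA'$ lie in $A$. Using \eqref{eq:five}, we find that
\begin{equation}\label{eq:Sigma}
|\Sigma|\gg m^{-d}\vol\Pi,\qquad g\iota(\Sigma)\subset\iota(5\Pi\cap\Z^D),\qquad
\gamma_1^{-1}\iota(\Sigma)\subset B(0,10bR/m).
\end{equation}
By Lemma~\ref{lem:box}, there are positive integers $t$ and $j$, independent of $R$,
such that $g\iota(tx)\in\iota(j\Pi\cap\Z^D)$ for all $x\in\Pi\cap\Z^D$. For the standard
basis vectors $e_i$, write $g\iota(te_i)=\iota(x_i)$ with $x_i\in j\Pi\cap\Z^D$. Since
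$\iota$ is injective on $2j\Pi\cap\Z^D$, induction gives $ax_i\in j\Pi$ for
$1\le a\le\ell_i$. Thus the matrices with columns $x_i/t$ represent $g$. The same
applies to $g^{-1}$, so $\cG\subset\Gamma_0$. By Lemma~\ref{lem:large}, $\Gamma_0$ has
finite index in $\Gamma$. It therefore acts irreducibly on $\R^d$, and $\pi$ is
surjective.

Finally, let $Z_R=\Z^D\cap T_R(g)^{-1}\Z^D$, which contains $t\Z^D$, and let
\[
\cK=\{x\in\R^D:|x|_\infty\le6,\ |T(g)x|_\infty\le6,\ |\gamma_1^{-1}\pi x|\le11b/m\}.
\]
By \eqref{eq:Sigma} and (iii), $T_R(g)\Sigma\subset5\Pi\cap\Z^D$ for large $R$. Hence
$\Sigma\subset Z_R\cap J\cK$. Counting lattice points by means of (ii), we get
\[
m^{-d}\ll\vol(\cK)/[\Z^D:Z_R].
\]
Since $\det\gamma_1=1$, the set $\pi(\cK)$ has volume $O(m^{-d})$. Each fibre of $\pi$
meets $\cK$ in a subset of a translate of $2(\cK\cap U)$, whose volume in $U$ is
$O(1/\max(1,\|T(g)|_U\|))$. The lemma follows by Fubini's theorem.
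\end{proof}

\begin{lemma}\label{lem:integral}
The group $\Gamma_1=\{g\in\Gamma_0:T_R(g)\in\GL_D(\Z)\text{ for large }R\}$ has finite
index in $\Gamma$. For $g\in\Gamma_1$ and $R$ large in terms of $g$, the eigenvalues of
$T_R(g)$, with multiplicity, are those of $g$ together with $D-d$ numbers of modulus $1$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:action} to $g$ and $g^{-1}$. For $g\in\cG$ and large $R$, the
lattice $T_R(g)\Z^D$ then belongs to a finite set independent of $g$ and $R$. We may
assume that it is eventually constant for each $g$. It takes a single value on some
large set $\cG'\subset\cG$. For $g_0\in\cG'$, the set $g_0^{-1}\cG'$ is large, lies in
$\Gamma_1$, and has relatively compact image in $\GL(U)$. By Lemma~\ref{lem:large},
$\Gamma_1$ has finite index and $T(\Gamma_1)|_U$ is relatively compact. So $T(g)$ has the
stated eigenvalues. The characteristic polynomial of $T_R(g)$ is integral and converges
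to that of $T(g)$, so the two eventually agree.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rigid}}
The last step follows the usual pattern of arithmeticity criteria (cf.\ \cite{Vin}).
Let $\mathfrak A$ be the $\Q$-span of $\Gamma_1$ in $\Mat_d(\R)$. Its real span is all of
$\Mat_d(\R)$. Since $\Gamma_1$ is finitely generated, it preserves $\iota(\Z^D)$ and
$W=\iota(\Q^D)$ for all large $R$. By irreducibility $W$ spans $\R^d$, so $\mathfrak A$
acts faithfully on $W$ and has finite dimension. A nilpotent ideal of $\mathfrak A$ would
span one of $\Mat_d(\R)$, and the centre of $\mathfrak A$ consists of scalars. Thus
$\mathfrak A$ is central simple over a number field $F\subset\R$, and
$\mathfrak A\otimes_F\R=\Mat_d(\R)$.

We may assume that, for a fixed $z'\in\Gamma z$, the set $A'=A\cap\Gamma_1z'$ has
$\gg R^{n-1}$ elements. We claim that $z'\in W$ for large $R$. If not, the left ideal
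$\{\xi\in\mathfrak A:\xi z'\in W\}$ is generated by an idempotent other than $1$, and so
kills a non-zero vector $v\in\R^d$. This ideal contains $\gamma-\gamma'$ whenever
$\gamma,\gamma'\in\Gamma_1$ and $\gamma z',\gamma'z'\in A'$. Hence $v'=\gamma v$ is the
same for all such $\gamma$, and $\ip p{v'}=\ip{z'}v$ for all $p\in A'$. But by
\eqref{eq:five} and Lemma~\ref{lem:box}, applied to $\Sigma(A')$, the set $A'-A'$ spans
$W$ over $\Q$, and hence spans $\R^d$. This contradiction proves the claim.

So the fixed space $V=\mathfrak Az'$ lies in $W$ for all large $R$. It spans $\R^d$, and
$\Gamma_1$ preserves the full lattice $V\cap\iota(\Z^D)$. For each embedding
$\sigma:F\to\C$, the isomorphism $\mathfrak A\otimes_\sigma\C\cong\Mat_d(\C)$ gives a
representation $g\mapsto g^\sigma$ of $\Gamma_1$. Its image spans $\Mat_d(\C)$, and
$\tr g^\sigma=\sigma(\tr g)$. Each of these representations occurs $(\dim_FV)/d$ times in
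$V\otimes_\Q\C$.

The eigenvalues of $g\in\Gamma_1$ on $V\otimes_\Q\C$ occur, with multiplicity, among those
of $T_R(g)$. Applying Lemma~\ref{lem:integral} to a loxodromic element, we get
$\dim_FV=d$. The same lemma then shows that for $\sigma\ne\mathrm{id}$, all eigenvalues of
all the $g^\sigma$ have modulus $1$. Choose $g_i\in\Gamma_1$ such that the $g_i^\sigma$
form a basis of $\Mat_d(\C)$. The numbers $\tr(g^\sigma g_i^\sigma)$ are bounded, so
$\Gamma_1^\sigma$ is a bounded group.

The $\Gamma_1$-invariant bilinear forms on $\R^d$ make up a line, which in a basis of $V$
is defined by linear equations over $F$. Since $\ip{z'}{z'}=1$, our form is $F$-valued on
$V$. For $\sigma\ne\mathrm{id}$ and $g\in\Gamma_1$, the identity $\tr g=\tr g^{-1}$ gives
$\tr g^\sigma=\overline{\tr g^\sigma}$. The traces span $F$ over $\Q$, so $\sigma$ is real.
The bounded group $\Gamma_1^\sigma$ preserves a definite form on $V\otimes_\sigma\R$, and by
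absolute irreducibility this is proportional to the conjugate of $\ip\cdot\cdot$. Thus $z'$
is rational, and so is its translate $z$.\qed

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}
Fix a smooth function $\chi\ge0$, supported in $[\frac14,4]$ and equal to $1$ on
$[\frac12,3]$. Put $d\m_X(y)=\chi(y/X)\,d\m(y)$ and $Q=2\sqrt X$, and define
\[
\Phi(\alpha)=X^{1-n}\int e(-\alpha y)\,d\m_X(y),\qquad
\Omega(\alpha)=1+\min\bigl(Q^2|\alpha|,|\alpha|^{-1}\bigr).
\]

\subsection{Splitting at the midpoint}
\begin{lemma}\label{lem:Phi}
There is an absolute constant $C_1$ such that, for fixed $r\in[1+C_1/n,2]$,
\[
X\int_{-1}^1\bigl(\Omega^{10}|\Phi|\bigr)^r\,d\alpha\ll1.
\]
If $z$ and $w$ are not both rational, then also
$X\int_{\Delta^{-1}\le|\alpha|\le\Delta}|\Phi|^r\,d\alpha\to0$ for each fixed $\Delta\ge1$.
\end{lemma}
\begin{proof}
For $p,q\in\H^n$ with $\ip pq=y$, let $W(y)$ be the hyperbolic volume of the set of $x$
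such that $\ip xp$ and $\ip xq$ both lie in $[Q,2Q]$. Write these two numbers as $aQ$ and
$bQ$, and resolve $x$ along and orthogonally to the span of $p$ and $q$. For
$y\in[X/4,4X]$ this gives
\[
W(y)=\frac{\vol(S^{n-2})Q^2}{\sqrt{y^2-1}}\int_1^2\!\!\int_1^2
\left(\frac{Q^2(2aby-a^2-b^2)}{y^2-1}-1\right)^{\frac{n-3}2}da\,db.
\]
For $y=tX$, the expression in parentheses is $8ab/t-1+O(1/X)\ge\frac12$. Hence each
derivative of $\chi(t)/W(tX)$ is bounded, uniformly for large $X$.

Let $\mathcal F$ be a fundamental domain for $\Gamma$. By unfolding,
\[
\int W(y)e(-\alpha y)\,d\m(y)=\int_{\mathcal F}\sum_{\gamma_1,\gamma_2}
e(-\alpha\ip{\gamma_1z}{\gamma_2w})\,dx,
\]
where the sum is restricted by $\ip x{\gamma_1z},\ip x{\gamma_2w}\in[Q,2Q]$. Move $x$ to
$o$ by an element of $G$. The points $\gamma_1z$ and $\gamma_2w$ then run, with constant
multiplicity, over two admissible sets, with $\delta$ independent of $x$. Let $S_x$ be the
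function $S_{P,P'}$ for these sets. Fourier inversion of $\chi(t)/W(tX)$ gives
\[
|\Phi(\alpha)|\ll\int_{\mathcal F}\int_{|\beta|\le1/Q}
\frac{XS_x(\alpha-\beta)}{(1+X|\beta|)^{20}}\,d\beta\,dx+X^{-100}.
\]
The function $\Omega\ge1$ has Lipschitz constant $Q^2$, so
$\Omega(\alpha)\ll\Omega(\alpha-\beta)(1+X|\beta|)$. Also $\mathcal F$ has finite volume.
By Minkowski's inequality, the first assertion therefore reduces to the uniform bound
$X\int_{-2}^2(\Omega^{10}S_x)^r\ll1$. By Proposition~\ref{prop:bil}(b) and $S_x\le1$, we
have $\Omega^{10}S_x\ll S_x^{1-500/(n-1)}$. The bound now follows from
Proposition~\ref{prop:bil}(c), if $C_1$ is large enough.

For the second assertion, let $I=\{1/(2\Delta)\le|\alpha|\le2\Delta\}$. For each fixed $x$,
Proposition~\ref{prop:rigid}, applied to a conjugate of $\Gamma$ and whichever base point
is not rational, shows that $\sup_IS_x\to0$. By Proposition~\ref{prop:bil}(c),
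$X\int_IS_x^r\ll_\Delta(\sup_IS_x)^{1/n}$, uniformly in $x$. We conclude by Minkowski's
inequality and dominated convergence.
\end{proof}

\subsection{The upper bounds}
By H\"older's inequality we may take $k\ge2$. If $c_0$ is small enough, then $r=k/(k-1)$
lies in the range of Lemma~\ref{lem:Phi}. Fix $\Delta\ge1$, and put
\[
f_1(y)=\left(\frac{\sin\pi\Delta y}{\Delta y}\right)^2
+\left(\frac{\cos\pi\Delta y}{\Delta y+\frac12}\right)^2,\qquad
f_2=u_{1/\Delta}-u_H.
\]
By \eqref{eq:tail}, $|u-u_{1/\Delta}|\ll f_1$. This is a crude form of the band-limited
approximation of Beurling and Selberg \cite{Vaa}. We now use Proposition~\ref{prop:smooth},
\eqref{eq:tail}, the bound $N(y)\ll y^{n-1}$ and the positivity of $\m_X$. They give
\[
|N-M|\ll f_1*\m_X+|f_2*\m_X|+o(X^{n-2})\quad\text{on }[X,2X].
\]
Both $\hat f_1$ and $\hat f_2$ are supported in $[-\Delta,\Delta]$. We have
$\hat f_1\ll\Delta^{-1}$ and $\hat f_2\ll|\alpha|^{-1}$, and $\hat f_2$ vanishes for
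$|\alpha|\le1/(2H)$.

If $1/Q\le|\alpha|\le1/\Delta$, then $\Omega\ge|\alpha|^{-1}\ge\Delta$. If
$1/(2H)\le|\alpha|\le1/Q$, then $\Omega\ge2X^{1/10}$ and $|\alpha|^{-1}\le\Omega^9$. So for
large $X$, both transforms are $O(\Delta^{-1}\Omega^{10})$ on $|\alpha|\le1/\Delta$. The
Hausdorff--Young inequality and Lemma~\ref{lem:Phi} now give
\[
\frac{E_k(X)}{X^{n-2}}\ll\frac1\Delta
+\Delta\left(X\int_{\Delta^{-1}\le|\alpha|\le\Delta}|\Phi|^r\,d\alpha\right)^{1/r}+o(1),
\]
with an implied constant independent of $\Delta$. Taking $\Delta=1$ shows that
$E_k(X)\ll X^{n-2}$ in all cases. If $z$ and $w$ are not both rational, we let $X\to\infty$
and then $\Delta\to\infty$ to obtain $E_k(X)=o(X^{n-2})$.

\subsection{The lower bound}
On $[X,2X]$, the function $N$ is constant on each of at most $D(2X)+1$ intervals, while
$M'\gg X^{n-2}$. An interval of length $l$ contributes $\gg X^{n-2}l^2$ to $\int|N-M|$. By
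Cauchy--Schwarz,
\begin{equation}\label{eq:lower}
E_k(X)\ge E_1(X)\gg\frac{X^{n-1}}{D(2X)+1}.
\end{equation}
It remains to show that $D(X)\ll X$ when $z$ and $w$ are rational. Let $(F,V)$ and $(F',V')$
be the data attached to $z$ and $w$. Let $\Gamma'$ be a normal subgroup of finite index that
preserves full lattices in both spaces. It then preserves a full lattice in every translate
$\gamma V'$, so it is enough to count the values $\ip z{\gamma w}$ with $\gamma\in\Gamma'$.

The traces of $\Gamma'$ lie in $F$ and are unbounded, but their images under any other
embedding of $F$ are bounded. Hence they generate $F$. The same holds for $F'$, so $F'=F$.
Thus $V$ and $V'$ are $F$-forms of one absolutely irreducible representation of $\Gamma'$,
and Schur's lemma gives $V'=\lambda V$ for some $\lambda\in\R^\times$. The numbers
$\lambda^{-1}\ip z{\gamma w}$ lie in a finitely generated subgroup of $F$, and their images
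under the other embeddings are bounded, by definiteness. Under the Minkowski embedding, those
of size $O(X)$ become points of a fixed lattice in a box with one side $O(X)$ and the others
bounded. So there are $O(X)$ of them, and the theorem is proved.\qed

\subsection{Proof of Corollary~\ref{cor:dist}}
We have just shown that $D(X)\ll X$ in the rational case. The lower bounds for $D(X)$ follow
from \eqref{eq:lower} and Theorem~\ref{th:main}. If $E_1(X)=o(X^{n-2})$, then by Markov's
inequality, $N-M$ is $o(X^{n-2})$ at both $Y$ and $Y+h$, for all $Y\in[X,2X]$ outside a set
of measure $o(X)$. This gives the last assertion.\qed

\appendix
\section{Auxiliary results}\label{app:tools}
The first result is a special case of the double large sieve \cite[Lemma~2.4]{BI}.
\begin{theorem}[Bombieri--Iwaniec]\label{th:dls}
Let $\nu$ and $\nu'$ be finitely supported positive measures on $B(0,30Q)\subset\R^d$. If
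$|f|,|g|\le1$, $|\alpha|\ge Q^{-2}$ and $\rho=1/(|\alpha|Q)$, then
\[
\left|\iint f(x)g(y)e(\alpha\ip xy)\,d\nu(x)\,d\nu'(y)\right|^2
\ll_d(|\alpha|Q^2)^d\Col_\rho(\nu)\Col_\rho(\nu').
\]
\end{theorem}

The next three can be found in \cite[Chs.~2, 3, 5 and 6]{TV}. A \emph{progression} of rank
$D$ and size $\prod(2\ell_i+1)$ is a set
$\{v_0+\sum_{i=1}^Da_iv_i:a_i\in\Z,\ |a_i|\le\ell_i\}$.
\begin{theorem}[Balog--Szemer\'edi--Gowers, Pl\"unnecke--Ruzsa]\label{th:bsg}
Let $\Sigma$ be a finite subset of an abelian group with
$\|1_\Sigma*1_\Sigma\|_2^2\ge|\Sigma|^3/t$, where $t\ge2$. Then some
$\Sigma'\subset\Sigma$ satisfies $|\Sigma'|\ge t^{-C}|\Sigma|$ and
$|(\Sigma'-\Sigma')^{[j]}|\le t^{Cj}|\Sigma|$ for all $j$.
\end{theorem}
\begin{theorem}[Freiman]\label{th:freiman}
A finite subset $A$ of a torsion-free abelian group with $|A+A|\le t|A|$ lies in a
progression of rank $O_t(1)$ and size $O_t(|A|)$.
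\end{theorem}
\begin{theorem}[Discrete John theorem]\label{th:john}
If $\cK\subset\R^D$ is a symmetric convex body, then $\cK\cap\Z^D$ lies in a progression in
$\Z^D$ with $v_0=0$, rank at most $D$ and size $O_D(|\cK\cap\Z^D|)$.
\end{theorem}

We also use the facts that a lattice in $G$ is finitely generated and Zariski dense
\cite{Rag}. In particular, it spans $\Mat_d(\R)$. The last two lemmas are of a standard kind,
and we include their proofs.

\begin{lemma}\label{lem:box}
Given $D$ and $\varepsilon>0$, there are positive integers $t$ and $t'$ with the following
property. Let $\Pi=\prod_{i=1}^D[-\ell_i,\ell_i]$ with all $\ell_i\ge t'$, and let
$\Sigma\subset5\Pi\cap\Z^D$ satisfy $|\Sigma|\ge\varepsilon\vol\Pi$. Then
$tx\in(\Sigma-\Sigma)^{[t']}$ for all $x\in\Pi\cap\Z^D$.
\end{lemma}
\begin{proof}
Implied constants here depend on $D$ and $\varepsilon$. Some line parallel to $e_i$ contains
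$\gg\ell_i$ points of $\Sigma$. So the symmetric set
$\Sigma_i=\{a\in\Z:ae_i\in\Sigma-\Sigma\}$ has $\gg\ell_i$ elements. Its largest element
$a_i$ is $\asymp\ell_i$, and its greatest common divisor $t_i$ is $O(1)$. The image of
$\Sigma_i$ generates $t_i\Z/a_i\Z$ and has density $\gg1$. The associated Cayley graph has
bounded diameter, since the neighbourhoods of every third vertex on a shortest path are
disjoint. Adding boundedly many copies of $\pm a_i$, we see that every multiple of $t_i$ of
size $O(\ell_i)$ is a sum of $O(1)$ elements of $\Sigma_i$. Take $t$ divisible by all possible
values of the $t_i$.
\end{proof}

\begin{lemma}\label{lem:large}
Suppose that a subgroup $\Gamma'$ of $\Gamma$ contains a large set $\cG$. Then $\Gamma'$ has
finite index. If moreover $\varrho:\Gamma'\to\GL(U)$ is a finite-dimensional real
representation and $\varrho(\cG)$ is relatively compact, then so is $\varrho(\Gamma')$.
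\end{lemma}
\begin{proof}
Let $\Gamma$ act on a measure space $Y$, preserving the measure. Suppose that
$0\le f\in L^2(Y)$ and $(\gamma f,f)\gg1$ for $\gamma$ in a large set. We claim that $L^2(Y)$
contains a non-zero invariant vector. If not, the induced representation of $G$ has none, and
its matrix coefficients vanish at infinity by the Howe--Moore theorem \cite{HM}. Let
$\mathcal O$ be a small neighbourhood of $1$ in $G$. The induced vector
$\tilde f(g)=\sum_\gamma1_{\mathcal O}(g\gamma)\gamma f$ satisfies
$(g\tilde f,\tilde f)=\sum_\gamma\vol(g\mathcal O\cap\mathcal O\gamma)(\gamma f,f)$. Therefore
\[
\vol(\mathcal O)^2\sum_{\|\gamma\|\le t}(\gamma f,f)
\le\int_{\|g\|\le2t}(g\tilde f,\tilde f)\,dg=o(t^{n-1}),
\]
which is a contradiction.

Taking $Y=\Gamma/\Gamma'$, with $f$ the indicator of the trivial coset, shows that the index
is finite. So $\Gamma'$ is a lattice. Apply the claim to its action on the closure $Y$ of
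$\varrho(\Gamma')$, with left Haar measure, taking for $f$ the indicator of a large compact
set. An invariant vector is constant, so $Y$ has finite Haar measure and is compact.
\end{proof}

\end{document}
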